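\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{fact}{Fact}[section]
\newtheorem{remark}{Remark}
\newenvironment{reminder}[1]{\medskip\noindent{\bf Reminder of #1.\ }\em}{\smallskip}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\eps{\varepsilon}
\def\poly{\mathrm{poly}}
\def\conv{\mathrm{conv}}
\def\tr{\mathrm{tr}}
\def\cE{\mathcal E}
\def\cP{\mathcal P}
\def\cQ{\mathcal Q}
\def\cV{\mathcal V}

\title{Averages of Random Examples and\\ Subexponential-Time Learning of Polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We learn intersections of polynomially many halfspaces in subexponential time, in the distribution-free PAC model, with no assumption on weights or margins. The starting point is that the average of a few random grid points has a good chance of lying deep inside their distribution, whatever that distribution is. We obtain the following algorithms:
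\begin{itemize}
\item {\bf Polytopes over the Boolean Cube:} Intersections of $k$ halfspaces over $\{0,1\}^n$ can be learned in time $2^{O(\sqrt{n\log n\log k})}\poly(k)$. For $\sqrt n\le k\le\poly(n)$, the exponent is within a logarithmic factor of the statistical query lower bound of Klivans and Sherstov. The algorithm also tolerates arbitrary one-sided label noise.
\item {\bf Polytopes in $\R^n$:} Intersections of $k$ halfspaces over $\R^n$ can be learned in time $2^{O(n^{5/6}\log^3n\log^2k)}$. Earlier $2^{o(n)}$-time algorithms needed $k=O(\log n/\log\log n)$ (Alman, Patel and Servedio, 2026) or a margin (Patel and Vempala, 2026).
\end{itemize}
\end{abstract}

\section{Introduction}

Many distribution-free learning algorithms come from the polynomial method. One shows that each function in a class is the sign of a polynomial of degree $d$, and then finds such a polynomial by linear programming in time $n^{O(d)}$. This approach has been applied to DNF formulas~\cite{KS04} and to intersections of halfspaces with small weights or large margins~\cite{KOS04,KS08}.

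The complement of an intersection of halfspaces is an OR of threshold functions. Alman, Chan and Williams~\cite{ACW16} studied representations of such ORs when the thresholds are unweighted. They obtained degree $O(\sqrt{n\log(nk)})$ for an OR of $k$ thresholds, and went further in a probabilistic setting by dividing the work in two. A small random sample of the input bits, of which only the \emph{sum} is used, decides a threshold unless the input lies in a narrow window. A rapidly growing function then handles the window, and the sample size is balanced against its width.

In this work, we allow arbitrary weights. Low-degree sign representations are then unavailable, since an intersection of two halfspaces can require degree $\Omega(n)$~\cite{She13}. Our algorithms also use sampling, but of the examples in a data set rather than the bits of one input. We sample a few examples, use only their sum, and balance the sample size against what the sum fails to capture.

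Learning intersections of halfspaces (\emph{polytopes}, for short) has been a central problem of learning theory since the work of Baum~\cite{Bau90}. There are many algorithms for special distributions (e.g.~\cite{BK97,KOS04,Vem10}), and there are hardness results for arbitrary ones~\cite{KSh07,KSh09}. To our knowledge, it was open whether polytopes with $\poly(n)$ facets can be learned in time $2^{o(n)}$ under arbitrary distributions, even on the Boolean cube.

\subsection{Our Results}

\textbf{The Depth of a Random Average.} The \emph{(Tukey) depth} of a point in a distribution $\mu$ is the infimum of $\mu(H)$ over closed halfspaces $H$ containing the point. Write $[M]=\{0,\ldots,M-1\}$, where $M\ge2$.

\begin{theorem}\label{thm:depth}
For every distribution $\mu$ on $[M]^n$ and every integer $j\ge1$, there is an $i\in\{1,\ldots,j\}$ such that, with probability at least $2^{-j-1}$, the average of $i$ independent samples from $\mu$ has depth at least $(jM)^{-n/j}/(2j)$.
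\end{theorem}

\textbf{Polytopes over the Boolean Cube.} If we guess a few negative examples that violate the same facet, then their average lies outside the polytope. By Theorem~\ref{thm:depth}, \emph{any} hyperplane that separates this average from the positive examples is likely enough to cut off many other negative examples. This gives:

\begin{theorem}\label{thm:cube}
For $k\ge2$, intersections of $k$ halfspaces over $[M]^n$ can be PAC learned under every distribution in time $2^{O(\sqrt{n\log(nM)\log k})}\cdot\poly(k,1/\eps)$. The hypothesis is an intersection of halfspaces.
\end{theorem}

The closest earlier results are two. Alman, Patel and Servedio~\cite{APS26} learn any function of $k$ halfspaces over $\R^n$ in time $2^{\sqrt n(\log n)^{O(k)}}$, which is $2^{o(n)}$ only for $k=O(\log n/\log\log n)$. Patel and Vempala~\cite{PV26} learn polytopes with margin $\rho$ in time $2^{O(\sqrt{n\log(1/\rho)\log k})}\poly(k,1/\eps,1/\rho)$. Our bound has the same shape as theirs, with the precision of the examples in place of the margin. The difference matters on the cube, where the margin of a single halfspace can be $2^{-\Theta(n\log n)}$~\cite{Has94}.

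The exponent $\sqrt n$ is probably the right one: statistical query algorithms need $2^{\Omega(\sqrt n)}$ queries to learn intersections of $\sqrt n$ halfspaces on the cube~\cite{KSh07}. Our algorithm is not a statistical query algorithm, so this is evidence of optimality and not a proof.

\textbf{Reliable Learning.} The algorithm needs only that the positive labels are correct. It therefore works in the reliable agnostic model of Kalai, Kanade and Mansour~\cite{KKM12}.

\begin{theorem}\label{thm:reliable}
Suppose labeled examples $(x,y)$ come from any distribution on $[M]^n\times\{\pm1\}$, and let $P^*$ be any intersection of $k$ halfspaces with $\Pr[y=1,\,x\notin P^*]=0$. In time $2^{O(\sqrt{n\log(nM)\log(2k/\eps)})}\poly(k,1/\eps)$ we can find a polytope $P$ with
\[\Pr[y=1,\,x\notin P]\le\eps\qquad\text{and}\qquad\Pr[y=-1,\,x\in P]\le\Pr[y=-1,\,x\in P^*]+\eps.\]
\end{theorem}

For $k=1$, Kanade and Thaler~\cite{KT14} obtained a comparable bound for majorities. Theorem~\ref{thm:reliable} allows arbitrary weights.

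\textbf{Polytopes in $\R^n$.} Theorem~\ref{thm:depth} fails for real vectors. Nevertheless, we can remove all dependence on precision, at the price of a larger exponent:

\begin{theorem}\label{thm:real}
For $k\ge2$, intersections of $k$ halfspaces over $\R^n$ can be PAC learned under every distribution in time $2^{O(n^{5/6}\log^3n\log^2k)}\cdot\poly(1/\eps)$.
\end{theorem}

We briefly outline the proof. The obstacle is that the distances from the examples to a facet may occupy many different scales. We partition the positive examples into cells, without reference to any facet. If the violators of the facet are spread unevenly over the cells, we pass to a cell in which they are more common, which is cheap. Otherwise, sums of random examples and a short guessed advice string locate the facet up to a low-dimensional subspace, across all scales at once. This confines the distances to a window of polynomial width, where an exponential reweighting finishes the job. This division of the work resembles that in~\cite{ACW16}, with Gaussian caps in the role of Chebyshev polynomials.

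\section{Preliminaries}

\textbf{Notation.} Sets of examples are multisets. We identify a vector $v$ with the function $v(x)=\langle v,x\rangle$, and $B$ denotes the Euclidean unit ball. To \emph{guess} an object is to choose it at random; we account for the probability of guessing correctly.

\textbf{Learning.} A PAC learner receives independent labeled examples from an unknown distribution and must output, with probability $2/3$, a hypothesis of error at most $\eps$. We use standard uniform convergence and $\eps$-net bounds~\cite{BEHW89}. An intersection of $t$ halfspaces has VC dimension $O(nt\log(2t))$. A \emph{region of size $\sigma$} is a subset of $\R^n$ defined by a Boolean formula of size $\sigma$ whose atoms are polynomial inequalities of degree at most $4$. Such regions have VC dimension $\poly(n,\sigma)$. By boosting~\cite{Fre95}, a distribution-free learner with error $1/2-\gamma$ yields one with error $\eps$, at an overhead of $\poly(1/\gamma,1/\eps)$.

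Theorem~\ref{thm:real} is stated for unit-cost real arithmetic, with square roots and Gaussian sampling. In this model a linear program with $m$ constraints in $\R^n$ can be solved in expected time $\poly(m)2^{O(\sqrt{n\log n})}$~\cite{MSW96}.

\textbf{Isotropic Position and Spanners.} We use two algorithmic tools.

\begin{lemma}[\cite{DTK23}]\label{lem:forster}
Given a finite multiset $X\subseteq\R^n\setminus\{0\}$, one can find in randomized polynomial time a subspace $V$ containing at least a $1/n$ fraction of $X$, and an invertible map $A:V\to V$, such that the unit vectors $\hat x=Ax/\|Ax\|$ for $x\in X\cap V$ satisfy $\E[\hat x\hat x^T]\succeq I/(2n)$ on $V$.
\end{lemma}

\begin{lemma}[\cite{AK08}]\label{lem:spanner}
Given a finite set that spans a space $V$, one can find in polynomial time a basis of $V$ inside the set such that every member of the set has all its coordinates in $[-2,2]$.
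\end{lemma}

\begin{fact}\label{fact:lev}
Let $x_1,\ldots,x_{t+1}$ be i.i.d.\ vectors in a space of dimension $r$. With probability at least $1-2r/(t+1)$, we have $x_{t+1}=\sum_{i\le t}\alpha_ix_i$ for some $\alpha$ with $\|\alpha\|\le1$.
\end{fact}
\begin{proof}
The $t+1$ leverage scores sum to at most $r$, and a vector whose score is at most $1/2$ has such a representation.
\end{proof}

\textbf{Ellipsoids.} Let $0<\tau<1$. For a set $C$ of unit vectors in a space of dimension $n'\le n$, let $\cE(C)=A_C^{1/2}B$ be the smallest origin-centered ellipsoid containing $C\cup\tau B$, and put
\[\Phi(C):=\ln\big(\mathrm{vol}\,\cE(C)/\mathrm{vol}\,\tau B\big)\in[0,\,n\ln(1/\tau)].\]
Note that $\Phi$ is monotone in $C$. By John's theorem~\cite{Joh48}, $A_C=\sum_i c_ix_ix_i^T$ with $x_i\in C\cup\tau B$, $c_i\ge0$ and $\sum_ic_i=n'$. Consequently $\cE(C)\subseteq\sqrt n\,(\conv(\pm C)+\tau B)$ and $A_C\preceq nI$. We treat $\cE(C)$ as computed exactly. An enclosing ellipsoid with log-volume within $1$ of optimal can be found in polynomial time for our value of $\tau$~\cite{Kha96}, and using it changes only constants.

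\begin{fact}\label{fact:ell}
If $W\subseteq C$ and $\Phi(W)\ge\Phi(C)-D$, then $\cE(C)\subseteq2\cE(W)+L$ for some subspace $L$ of dimension at most $4D$.
\end{fact}
\begin{proof}
Choose coordinates in which $\cE(C)=B$. The eigenvalues $\lambda_i$ of $A_W$ satisfy $\sum\lambda_i\le n'$ by John's theorem, and $\sum\ln\lambda_i\ge-2D$. So the nonnegative numbers $\lambda_i-1-\ln\lambda_i$ sum to at most $2D$, and at most $4D$ eigenvalues are below $1/4$. Let $L$ be the span of their eigenvectors.
\end{proof}

\begin{fact}\label{fact:tri}
Let $0<\rho<1$, $t\le1/\rho$ and $\eta=\rho^{3/2}/(2t)$. Consider a $t\times t$ matrix with entries in $[-1,1]$, whose entries have absolute value at least $\rho$ on the diagonal and at most $\eta$ below it. If it is entrywise within $\eta$ of a matrix of rank $r$, then $t\le5r$.
\end{fact}
\begin{proof}
Assume $t>r$, and zero out the entries below the diagonal. The resulting determinant has absolute value at least $\rho^t$. All singular values are at most $t\le1/\rho$, and all but $r$ of them are at most $2t\eta=\rho^{3/2}$. Hence $t\ge-r+\frac32(t-r)$.
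\end{proof}

\textbf{Related Sampling Arguments.} Several of our ingredients have precedents. Balancing $j$ samples against a residual cost of $n/j$ goes back to the disjointness protocol of Babai, Frankl and Simon~\cite{BFS86}. Applying the pigeonhole principle to the averages of random tuples is the method of Croot and Sisask~\cite{CS10}. Gaussian caps appear in Rothvoss's proof~\cite{Rot14} of Lovett's bound for the log-rank conjecture. They were brought to learning, together with Forster's isotropic position, by Alman, Patel and Servedio~\cite{APS26}. Using linear programs to infer facts about many points from facts about a few is in the spirit of Kane, Lovett, Moran and Zhang~\cite{KLMZ17}.

\section{The Depth of a Random Average}

In this section, we show that a tuple all of whose partial averages are shallow can be described too cheaply, given its sum.

\begin{reminder}{Theorem~\ref{thm:depth}}
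For every distribution $\mu$ on $[M]^n$ and every $j\ge1$, there is an $i\le j$ such that, with probability at least $2^{-j-1}$, the average of $i$ independent samples has depth at least $\alpha:=(jM)^{-n/j}/(2j)$.
\end{reminder}

\begin{proof}
For each point $z$ of depth less than $\alpha$, fix a closed halfspace $H(z)\ni z$ with $\mu(H(z))<\alpha$. For all other $z$, let $H(z)=\emptyset$. Call a tuple $(x_1,\ldots,x_j)$ \emph{shallow} if the average of each nonempty subtuple has depth less than $\alpha$.

A halfspace that contains the average of some points contains at least one of them. So from a shallow tuple we can repeatedly remove a point lying in $H(z)$, where $z$ is the average of the points that remain. Thus there is a permutation $\pi$ such that, writing $z_i=x_{\pi(1)}+\cdots+x_{\pi(i)}$,
\[x_{\pi(i)}\in H(z_i/i)\qquad\text{for all }i=1,\ldots,j.\]
Fix $\pi$ and a candidate value for $z_j$. Reveal $x_{\pi(j)},x_{\pi(j-1)},\ldots$ in this order, and define $z_{i-1}=z_i-x_{\pi(i)}$. Each halfspace is determined before the corresponding point is revealed, so all $j$ memberships hold with probability at most $\alpha^j$.

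There are at most $(jM)^n$ possible sums. Hence a random tuple is shallow with probability at most $(jM)^n\,j!\,\alpha^j\le1/2$. So one of the fewer than $2^j$ nonempty index sets has an average of depth at least $\alpha$ with probability at least $2^{-j-1}$.
\end{proof}

\begin{remark}\rm
For the uniform distribution on $\{0,1\}^n$, the average of $i$ samples typically has depth $e^{-\Omega(n/i)}$ by Hoeffding's inequality, so the exponent $n/j$ cannot be improved. The grid is also needed. The average of at most $n/2$ points on the moment curve lies on a face of the curve's convex hull, so it has depth $0$ in any continuous distribution on the curve.
\end{remark}

\section{Learning Polytopes over the Boolean Cube}

We now apply Theorem~\ref{thm:depth} to find a single useful halfspace. Both learning results then follow by greedy covering.

\begin{lemma}\label{lem:cut}
Let $X,Y\subseteq[M]^n$, let $0<\beta\le1/2$, and put $\Gamma=\sqrt{n\log(nM)\log(1/\beta)}$. Suppose some halfspace avoids $X$ and contains a set $T\subseteq Y$ with $|T|\ge\beta|Y|$. In time $2^{O(\Gamma)}\poly(|X|+|Y|,1/\beta)$ we can find, with high probability, a halfspace that avoids $X$ and contains at least $\alpha|T|$ points of $Y$, where $\alpha=2^{-O(\Gamma)}$.
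\end{lemma}
\begin{proof}
Let $j=\lceil\sqrt{n\log(nM)/\log(1/\beta)}\,\rceil$. Guess $i\le j$, and let $z$ be the average of $i$ random points of $Y$. If $z\notin\conv(X)$, use linear programming to find a closed halfspace that contains $z$ and avoids $X$.

Apply Theorem~\ref{thm:depth} to the uniform distribution on $T$. With probability at least $\beta^j2^{-j-1}/j$, all $i$ points lie in $T$ and $z$ has depth at least $\alpha=(jM)^{-n/j}/(2j)=2^{-O(\Gamma)}$ in $T$. In that event $z\notin\conv(X)$, and the halfspace we find contains $\alpha|T|$ points of $T$. Repeat, and keep the halfspace containing the most points of $Y$.
\end{proof}

\begin{reminder}{Theorem~\ref{thm:cube}}
Intersections of $k$ halfspaces over $[M]^n$ can be PAC learned in time $2^{O(\sqrt{n\log(nM)\log k})}\poly(k,1/\eps)$.
\end{reminder}
\begin{proof}
Draw $m$ examples, and let $X$ and $Y$ be the positive and negative ones. Some facet is violated by a $1/k$ fraction of $Y$. Apply Lemma~\ref{lem:cut} with $\beta=1/k$, delete from $Y$ the points that are cut off, and repeat. After $t=O((k/\alpha)\log(2/\eps))$ rounds, at most $\eps m/2$ negative examples remain. Output the intersection of the complements of the $t$ halfspaces. By uniform convergence, $m=\poly(n,t,1/\eps)$ suffices.
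\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reliable}]
Run the same algorithm with $\beta=\eps/(2k)$. Accept a halfspace only if it cuts off at least $\alpha\beta m$ remaining negative examples, and stop when none is found. There are at most $1/(\alpha\beta)$ rounds. While more than $\eps m/2$ remaining negative examples lie outside $P^*$, some facet of $P^*$ is violated by $\beta m$ of them, and Lemma~\ref{lem:cut} applies. So the output contains every positive example, and at most $\eps m/2$ negative examples outside $P^*$. Uniform convergence completes the proof.
\end{proof}

\section{Learning Polytopes in $\R^n$}

After appending a coordinate equal to $1$, we may assume that all examples are nonzero and all facets pass through the origin. We also assume that $n$ is large, since in bounded dimension one can cover greedily using all halfspaces on the sample.

Let $X$ and $Y$ be the positive and negative examples. Fix a vector $w$ with $w(x)\ge0$ on $X$, and let $T=\{x\in Y:w(x)<0\}$. The algorithm knows neither $w$ nor $T$. For a set $\Omega$, write $X(\Omega)$ and $T(\Omega)$ for the fractions of $X$ and $T$ that lie in $\Omega$. Call $\Omega$ \emph{final} if $|Y\cap\Omega|\ge2|X\cap\Omega|$. Set
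\[K=n^{5/6},\quad h=n^{-1/6}\ln n,\quad\Lambda=\lceil n^{1/3}\rceil,\quad j=\lceil\sqrt n\,\rceil,\quad\tau=n^{-100},\quad K'=c_1K\ln^2n\ln(nk),\]
where $c_1$ is a large constant. The main lemma increases the density of $T$, at a cost proportional to the increase.

\begin{lemma}\label{lem:move}
Suppose $|T|\ge|X|/(2k)$ and $\log|X|\le\poly(n,\log k)$. There is a randomized procedure, running in time $\poly(|X|+|Y|)\,2^{O(K\log^3n)}$, that outputs a region $\Omega$ of size $2^{O(K)}\poly(\log k)$ with the following guarantee. For some $\Delta\in[h/2,1]$, with probability at least $e^{-K'\Delta}$,
\[T(\Omega)\ge e^{-K'\Delta},\qquad\text{and either $\Omega$ is final or }\ T(\Omega)\ge e^{\Delta}X(\Omega).\]
\end{lemma}

\subsection{Partitioning the Examples}

\textbf{Normalization.} Apply Lemma~\ref{lem:forster} repeatedly to the positive examples not yet covered, obtaining subspaces $V_1,V_2,\ldots$. Divide $\R^n$ into the pieces $V_i\setminus\bigcup_{l<i}V_l$ and one more piece containing no positive examples. There are $\nu=\poly(n,\log k)$ pieces. Since the values $T(\Omega)$ sum to $1$, some piece $\Omega$ satisfies
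\begin{equation}\label{eq:piece}
T(\Omega)\ge(1-h/4)X(\Omega)\qquad\text{and}\qquad T(\Omega)\ge h/(4\nu).
\end{equation}
Guess this piece. If it has no positive examples, output it. Otherwise restrict $X$, $Y$ and $T$ to it, replace each point $x$ by $\hat x$, and transform $w$ so that signs are preserved. From now on all points are unit vectors, $\E_{x\in X}[xx^T]\succeq I/(2n)$, and $|T|\ge|X|/(3k)$.

\textbf{Rich and fair cells.} Consider a partition of the unit sphere into cells. A cell $c$ is \emph{large} if $X(c)\ge e^{-K}$. The union of the other cells is the \emph{remainder} $J$. The \emph{cost} of the partition is
\[\sum_cX(c)\min\Big\{1,\ \frac1K\ln\frac1{X(c)}\Big\}.\]
For a large cell put $\Delta_c=h+\frac1K\ln\frac1{X(c)}\le2$. The partition is \emph{rich} if $T(c)\ge e^{\Delta_c}X(c)$ for some large cell, or if $T(J)\ge\max\{eX(J),h\}$. A cell is \emph{fair} if it is large and $T(c)\ge0.99X(c)$.

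\begin{lemma}\label{lem:fair}
If a partition has cost $O(h)$ and is not rich, then all but an $O(h)$ fraction of $X$ lies in fair cells.
\end{lemma}
\begin{proof}
We have $X(J)=O(h)$, and therefore $T(J)=O(h)$. Every large cell has $T(c)-X(c)\le4\Delta_cX(c)$. So the total excess of $T$ over $X$ is $O(h)$, and it equals the total deficit. A large cell that is not fair has deficit at least $X(c)/100$.
\end{proof}

\textbf{The coarse partition $\cP$.} For a cell $c$, the notations $\cE(c)$, $A_c$ and $\Phi(c)$ refer to the set $X\cap c$. A \emph{split} of $c$ is a set $W\subseteq X\cap c$ such that
\[X(W)\ge e^{-2K}\qquad\text{and}\qquad\Phi(W)\le\Phi(c)-\Lambda\ln(e/p),\quad\text{where }p=X(W)/X(c).\]
Applying the split replaces $c$ by $c\cap\cE(W)$ and $c\setminus\cE(W)$. The partition $\cP$ will be obtained from the trivial partition by applying splits.

\textbf{The fine partition $\cQ$.} Draw $\Lambda$ \emph{anchors} $a$ independently, each being the cell of $\cP$ that contains a random point of $X$. Let $E=\sum_aA_a$ and $\|y\|_E=(y^TE^{-1}y)^{1/2}$. Inside each cell of $\cP$, repeatedly choose a remaining positive example whose $\|\cdot\|_E$-ball of radius $4$ contains the most remaining positive examples, and make the remaining part of that ball a cell of $\cQ$. What is left at the end is one more cell. Large cells are produced before small ones.

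The unit ball of $\|\cdot\|_E$ is contained in $\sum_a\cE(a)$. Hence positive examples $x,x'$ in the same cell of $\cQ$ satisfy
\begin{equation}\label{eq:diff}
x-x'\in8\sum_a\cE(a).
\end{equation}

\begin{lemma}\label{lem:part}
(a) Any sequence of splits has length $e^{O(K)}$, and produces a partition $\cP$ of cost $O(h)$.

(b) If $\cP$ is not rich, then all anchors are fair with probability at least $2^{-\Lambda}$. Conditioned on this, $\cQ$ has cost $O(h)$ with probability at least $3/4$.
\end{lemma}
\begin{proof}
(a) The potential $\sum_cX(c)\Phi(c)$ lies in $[0,n\ln(1/\tau)]$. Suppose a split puts a fraction $p'\ge p$ of $X\cap c$ inside $\cE(W)$. The potential drops by at least $\Lambda X(c)p'\ln(e/p')\ge\Lambda e^{-2K}$, which bounds the number of splits. The entropy $\sum_cX(c)\ln(1/X(c))$ grows by at most $X(c)p'\ln(e/p')$. So the entropy never exceeds $n\ln(1/\tau)/\Lambda=O(hK)$.

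(b) The first claim follows from Lemma~\ref{lem:fair}. Condition on the anchors being fair, and let $c$ be one more independent random fair cell. By symmetry, $\tr(A_c(E+A_c)^{-1})$ has expectation at most $n/(\Lambda+1)$. In the norm $\|\cdot\|_E$, the number $r_c$ of semiaxes of $\cE(c)$ longer than $1$ is at most twice this trace, and no semiaxis is longer than $\sqrt n/\tau$. So $\cE(c)$ is covered by $(3\sqrt n/\tau)^{r_c}$ balls of radius $2$. The centers chosen inside $c$ are more than $4$ apart, so their number obeys the same bound.

Thus refining the fair cells adds $O(n\log n/\Lambda)=O(hK)$ to the entropy in expectation. The other cells contribute at most their total mass $O(h)$ to the cost. Now apply Markov's inequality.
\end{proof}

Call $\cP$ \emph{calm} if it is not rich and, conditioned on the anchors being fair, $\cQ$ is rich with probability at most $1/4$. A partition that is not calm will lead directly to a good region, so the next two subsections treat the calm case.

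\subsection{Locating the Facet with Sums of Random Examples}

Fix $\cP$ and $\cQ$. Let $s\ge0$ be the least number such that, in every fair cell of $\cP$ and of $\cQ$, at least $3/4$ of the positive examples have $w(x)\le s$. Call a positive example an \emph{inlier} if $w(x)\le s$. The norm of $w$ may be arbitrarily large compared with $s$. We show how to find a low-dimensional subspace that accounts for this.

For $F\subseteq X$, define a subspace $U(F)$ as follows. Apply Lemma~\ref{lem:spanner} to $F$ together with $n^{-4}$ times an orthonormal basis. Let $U(F)$ be the orthogonal complement of the chosen members of $F$. Then
\begin{equation}\label{eq:U}
\max_{x\in F}|u(x)|\le2n^{-3}\|u\|\ \text{ for }u\in U(F),\qquad\mathrm{dist}(v,U(F))\le n^6\max_{x\in F}|v(x)|\ \text{ for all }v.
\end{equation}
The first bound follows by expanding $x$ in the chosen basis. The second holds because the inverse of the basis matrix has entries at most $2n^4$ in absolute value, and hence norm at most $2n^5$.

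\textbf{A trial.} Given $\cP$, a trial makes the following random choices.
\begin{itemize}
\item Draw the anchors and build $\cQ$.
\item Draw $N=\Theta(n\log n)$ random \emph{seeds} from $X$. For each seed, draw a \emph{block} of $n^3$ random positive examples from its cell of $\cQ$. A block is fair if its cell is.
\item Draw $n^3$ random positive examples from each anchor. Let $Z$ consist of these and of all the blocks, so that $|Z|\le n^5$.
\item Draw $j$ more random positive examples from each anchor. Call this collection $S_0$.
\item Draw a random \emph{advice} string of $O(K\log^3n)$ bits. It begins with a list of the blocks claimed to be unfair.
\end{itemize}
For $R,S\subseteq X$ define the polyhedron
\[\cV(R,S):=\{v:\ v\ge0\text{ on }X,\ \ v\le1\text{ on }R,\ \ v\le\tau\text{ on }S\}.\]
Start with $R=Z$ and $S=S_0$, and perform up to $|Z|+1$ rounds of the following steps. The trial aborts if a step cannot be carried out.
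\begin{enumerate}
\item For each anchor $a$ compute $W_a=\{x\in X\cap a:\ v(x)\le n^3\tau\text{ for all }v\in\cV(R,S_0)\}$. If some $W_a$ is a split of $a$, report it and halt.
\item If the advice says to stop, output $\cQ$ and $U(R\cup\bigcup_aW_a)$.
\item Add to $S$ any points of $Z$ that the advice names for this step. Call $x$ and $x'$ \emph{close} if $|v(x-x')|\le\sqrt\tau$ for all $v\in\cV(R,S)$. In each block claimed to be fair, choose a \emph{center}: a point of the block that is close to more than half of the block.
\item Add to $S$ any points of $Z$ that the advice names for this step. Let $\cV'$ be the set of $v\in\cV(R,S)$ with $v\le2\sqrt\tau$ on all centers. Delete from $R$ each $x$ such that $v(x)>1/2$ for some $v\in\cV'$.
\end{enumerate}
All of these tests are linear programs.

\begin{lemma}\label{lem:trial}
If $\cP$ is calm, then with probability $e^{-O(K\log^3n)}$ a trial either reports a split, or outputs $\cQ$ and a subspace $U$ with $\dim U\le d=O(K\log^2n)$ and $\mathrm{dist}(w,U)\le n^6s/\tau$.
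\end{lemma}

\begin{proof}
\textbf{1. Typical samples.} By Lemmas~\ref{lem:fair} and~\ref{lem:part}, with probability at least $2^{-\Lambda-1}$ the anchors are fair and all but an $O(h)$ fraction of $X$ lies in fair cells of $\cQ$. Fix such anchors; this fixes $s$. Let $I$ be the set of inliers in $Z$, and let $G=\{\sum_{x\in I}\alpha_xx:\|\alpha\|\le1\}$. Each of the following holds with probability at least $0.9$, and we assume all four.
\begin{itemize}
\item[(i)] The average of $xx^T$ over the seeds is at least $1/(4n)$ times the identity (the matrix Chernoff bound~\cite{Tro12}).
\item[(ii)] Only $O(hN)=O(K\log^2n)$ blocks are unfair (Markov's inequality).
\item[(iii)] More than half of each fair block consists of inliers (the Chernoff bound).
\item[(iv)] In each anchor $a$, the set $I_a$ of inliers lying in $G$ contains at least half of $X\cap a$. (Apply Fact~\ref{fact:lev} with non-inliers replaced by $0$, and then Markov's inequality.)
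\end{itemize}

\textbf{2. The sum of $S_0$ certifies many points.} With probability at least $2^{-\Lambda j}$, the tuple $S_0$ lies in $\prod_aI_a^j$, and it is then uniform on this set. The sum of any tuple in this set lies in $\Lambda jG$. Partition $\Lambda jG$ into $e^{O(n\log n)}$ parts, such that any two points of a part differ by an element of $\tau G$. Classify tuples by the part containing their sum. With probability at least $1/2$, the class of $S_0$ contains an $e^{-O(n\log n)}$ fraction of $\prod_aI_a^j$. Assume this too.

Let $R\supseteq I$ and $v\in\cV(R,S_0)$. Then $|v|\le\sqrt{|Z|}$ on $G$. So the values of $v$ on any tuple in the class of $S_0$ sum to at most $\Lambda j\tau+\tau\sqrt{|Z|}\le n^3\tau$. These values are nonnegative, so each is at most $n^3\tau$. Hence the whole class lies in $\prod_aW_a^j$. Writing $p_a=X(W_a)/X(a)$, we get
\begin{equation}\label{eq:pa}
\sum_a\ln(e/p_a)=O\Big(\Lambda+\frac{n\log n}j\Big)=O(\sqrt n\log n).
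\end{equation}

\textbf{3. If there is no split, little is left over.} Suppose that $R\supseteq I$ and no $W_a$ is a split. By~\eqref{eq:pa} we have $X(W_a)\ge e^{-2K}$, so $\Phi(W_a)>\Phi(a)-\Lambda\ln(e/p_a)$. By Fact~\ref{fact:ell} there is a subspace $L$ of dimension $O(\Lambda\sqrt n\log n)=O(K\log n)$ with $\cE(a)\subseteq2\cE(W_a)+L$ for all $a$. By~\eqref{eq:diff}, the difference $y$ of two positive examples in one cell of $\cQ$ can be written as
\begin{equation}\label{eq:dec}
y=y_1+y_2+y_3,\qquad y_1\in16\sqrt n\sum_a\conv(\pm W_a),\quad y_2\in L,\quad\|y_3\|\le16\Lambda\sqrt n\,\tau.
\end{equation}

Let $F_0$ consist of the sets $W_a$ and the inliers of the fair blocks. We claim that every $F$ with $F_0\subseteq F\subseteq X$ has
\begin{equation}\label{eq:dim}
\dim U(F)\le\dim L+\#\{\text{unfair blocks}\}\le d.
\end{equation}
Otherwise some unit vector $u\in U(F)$ is orthogonal to $L$ and to the seeds of all unfair blocks. The seed $x$ of a fair block differs from a point of $F$ by a vector of the form~\eqref{eq:dec}, so $|u(x)|=O(n^{-2})$ by~\eqref{eq:U}. This contradicts (i).

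\textbf{4. The correct advice.} Consider the advice that lists the unfair blocks correctly and then acts as follows.
\begin{itemize}
\item In step 2, it stops as soon as $r:=\max_{x\in R}w(x)\le s/\tau$.
\item In step 3, while two inliers of some fair block are not close, it names such a pair.
\item In step 4, while some point of $I$ would be deleted, it names such a point.
\end{itemize}
With this advice $R$ always contains $I$, and $S$ contains only inliers. Centers exist by (iii), and each center is close to an inlier of its block.

If the trial does not stop in a given round, then $s/r<\tau$, so $w/r\in\cV(R,S)$. On the centers, $w/r$ is at most $\tau+\sqrt\tau$, so $w/r\in\cV'$. Therefore a point of $R$ attaining the value $r$ is deleted. So the trial reports a split or stops within $|Z|+1$ rounds.

Suppose it stops. If $s>0$ then $\tau w/s\in\cV(R,S_0)$, and if $s=0$ then every positive multiple of $w$ lies in $\cV(R,S_0)$. In both cases $0\le w\le s/\tau$ on $R\cup\bigcup_aW_a$. By~\eqref{eq:U} and~\eqref{eq:dim}, the output is as claimed.

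\textbf{5. The correct advice is short.} Consider any moment at which a name has just been given. Take $R$, $W_a$, $L$ and $F_0$ from the current round, in which no split was found. The set $R$ only shrinks, so every vector considered in steps 3 and 4 so far lies in $\cV(R,S_0)$. In particular, it takes values in $[0,n^3\tau]$ on each $W_a$, and in $[0,1]$ on $F_0$.

Let $y^{(1)},\ldots,y^{(t)}$ be the differences of the pairs named in step 3, over all rounds so far. Let $v_i$ witness that the $i$th pair was not close. Then $|v_i(y^{(i)})|>\sqrt\tau$, while $|v_i(y^{(l)})|\le\tau$ for $l<i$, and all values lie in $[-1,1]$. By~\eqref{eq:U}, we can write $v_i=u_i+v_i'$ with $u_i\in U(F_0)$ and $\|v_i'\|\le n^6$. By~\eqref{eq:dec},
\[\big|v_i(y^{(l)})-v_i(y^{(l)}_2)-u_i(y^{(l)}_3)\big|\le n^9\tau.\]
So the matrix $(v_i(y^{(l)}))$ is entrywise within $n^9\tau$ of a matrix of rank at most $\dim L+\dim U(F_0)\le2d$. Fact~\ref{fact:tri}, with $\rho=\sqrt\tau$, shows that $t$ cannot reach $10d+1$.

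Next let $x^{(1)},\ldots,x^{(t)}$ be the points named in step 4, with witnesses $v_i$. Then $v_i(x^{(i)})>1/2$, while $0\le v_i(x^{(l)})\le\tau$ for $l<i$. In the round of $v_i$, the inliers of each fair block were pairwise close, and one of them was close to the center. So $0\le v_i\le4\sqrt\tau$ on $F_0$, and by~\eqref{eq:U} the vector $v_i$ is within $4n^6\sqrt\tau$ of $U(F_0)$. Fact~\ref{fact:tri}, with $\rho=\tau^{1/4}$, shows that $t$ cannot reach $5d+1$.

Each name, together with its round and step, takes $O(\log n)$ bits. So the correct advice has $O(d\log n)=O(K\log^3n)$ bits. Multiplying the probabilities of all the events above proves the lemma.
\end{proof}

\subsection{Amplifying Inside the Window}

Once the values of $w$ lie in a window of polynomial width, we can suppress the larger ones. The next lemma is a form of the Gaussian cap argument of~\cite{Rot14,APS26}. Let $\theta=(2n)^{1/4}$ and $p=\Pr[N(0,1)\ge\theta]=e^{-O(\sqrt n)}$.

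Given the current positive examples $X'$, a \emph{cap step} does the following. Let $\Sigma=\sum_{x\in X'}xx^T$, and for $x$ in the span of $X'$ let $\tilde x$ be the unit vector in the direction of $\Sigma^{-1/2}x$. Draw a standard Gaussian vector $g$ in the span. Discard the points of the span with $\langle g,\tilde x\rangle<\theta$, and keep all other points.

\begin{lemma}\label{lem:cap}
Let $\tilde w$ be the unit vector in the direction of $\Sigma^{1/2}w$, or $0$ if that vector vanishes. Suppose the mean of $g$ is shifted to $-\theta\tilde w$. Then each point of $T$ is kept with probability at least $p$, and each point of $X'$ is kept with probability at most $p$. Moreover, the expected sum of $w(x)^2$ over the kept points of $X'$ is at most $\frac34p\sum_{x\in X'}w(x)^2$.
\end{lemma}
\begin{proof}
A point of the span is kept with probability $\Pr[N(0,1)\ge\theta+\theta\langle\tilde w,\tilde x\rangle]$, and $\langle\tilde w,\tilde x\rangle$ has the sign of $w(x)$. This gives the first two claims.

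For the third, we may assume $\tilde w\ne0$ and scale so that $\sum_{X'}w(x)^2=1$. Then $w(x)=\langle\tilde w,\tilde x\rangle\|\Sigma^{-1/2}x\|$ and $\sum_{X'}\|\Sigma^{-1/2}x\|^2\le n$. So the points with $\langle\tilde w,\tilde x\rangle<1/\sqrt{2n}$ contribute at most $1/2$ to the sum. Every other point of $X'$ is kept with probability at most $pe^{-\theta^2\langle\tilde w,\tilde x\rangle}\le p/e$.
\end{proof}

\begin{lemma}\label{lem:finish}
Given $\cP$, $\cQ$ and $U$ as in Lemma~\ref{lem:trial}, we can output with probability $e^{-O(d\log k)}$ a region $\Omega$ such that $T(\Omega)\ge e^{-O(K)}$, and either $\Omega$ is final or $T(\Omega)\ge e^{0.1}X(\Omega)$.
\end{lemma}
\begin{proof}
By the minimality of $s$, there is a fair cell $c$ of $\cP$ or $\cQ$ in which fewer than $3/4$ of the positive examples have $w(x)<s$. Guess it among the at most $2e^K$ large cells. If $c$ is final, output it. Otherwise $T\cap c$ is an $\Omega(1/k)$ fraction of $Y\cap c$. So we can guess $O(d)$ random points from any constant fraction of $T\cap c$, with success probability $e^{-O(d\log k)}$.

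Let $\Pi$ be the orthogonal projection onto $U$. Put $u=\Pi w$ and $\beta=n^6s/\tau$, so that $|w(x)-u(x)|\le\beta$ for all unit vectors $x$. Guess which of two cases holds.
\begin{itemize}
\item {\sc Case 1}: \emph{At least $1\%$ of $T\cap c$ has $u(x)<-\beta$.} All positive examples have $u(x)\ge-\beta$. Guess $O(d)$ random points from this part of $T\cap c$, and find a halfspace of $U$ that contains their projections and avoids $\Pi X$. By the $\eps$-net bound, with probability at least $1/2$ it contains the projections of half of this part. Its preimage in $c$ is a final region.

\item {\sc Case 2}: \emph{More than $99\%$ of $T\cap c$ has $|u(x)|\le\beta$.} This holds whenever Case 1 fails, because $u<\beta$ on $T$. It also implies $s>0$. Guess $1000d$ random points $x_i$ from this part, and let
\[\Omega_1=\Big\{x\in c:\ \Pi x=\sum_i\alpha_i\Pi x_i\text{ for some }\|\alpha\|\le1\Big\}.\]
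By Fact~\ref{fact:lev}, with probability at least $1/2$ the region $\Omega_1$ contains $98\%$ of $T\cap c$. Every point of $\Omega_1$ has $w(x)\le(\sqrt{1000d}+1)\beta=n^{O(1)}s$. Starting from $\Omega_1$, perform $t=O(\log n)$ cap steps, and let $\Omega$ be the region that survives.
\end{itemize}

It remains to analyze Case 2. Suppose first that each Gaussian is shifted as in Lemma~\ref{lem:cap}. Then $\E\,T(\Omega)\ge0.98p^tT(c)$. The surviving positive examples with $w(x)<s$ have expected mass at most $0.75p^tX(c)$. By the bound on $\sum w(x)^2$, the other survivors have expected mass at most $(3p/4)^tn^{O(1)}X(c)\le0.01p^tX(c)$, for a suitable $t$. Hence
\[\xi:=\frac{T(\Omega)}{T(c)}-1.2\,\frac{X(\Omega)}{X(c)}\]
satisfies $\xi\le1$ and $\E\,\xi\ge0.06p^t$. So $\xi\ge0.03p^t$ with probability at least $0.03p^t$. In that event $T(\Omega)\ge e^{-O(K)}$ and $T(\Omega)\ge1.2\cdot0.99\,X(\Omega)\ge e^{0.1}X(\Omega)$.

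The likelihood ratio of the shifted process with respect to the actual one has second moment at most $e^{t\theta^2}$. By Cauchy--Schwarz, the same event has probability at least $(0.03p^t)^2e^{-t\theta^2}=e^{-O(\sqrt n\log n)}$ in the actual process.
\end{proof}

\subsection{The Learning Algorithm}

\begin{proof}[Proof of Lemma~\ref{lem:move}]
After the normalization, start with the trivial partition $\cP$. Run a batch of $e^{c_2K\log^3n}$ independent trials, where $c_2$ is a large constant. If some trial reports a split, apply one such split and run a new batch. By Lemma~\ref{lem:part}(a), this ends after $e^{O(K)}$ batches. Then choose one of three options at random.
\begin{enumerate}
\item With equal probability, output the remainder of $\cP$, or the cell containing a random point of $X$ (provided it is large).
\item Draw fresh anchors, and do the same with $\cQ$.
\item Pick a random trial from the last batch, and apply Lemma~\ref{lem:finish} to its output.
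\end{enumerate}

By Lemma~\ref{lem:trial} and a union bound, with probability at least $1/2$ every batch that is run on a calm partition contains a successful trial. Assume this, and consider the last partition $\cP$.

Suppose $\cP$ is rich. If a large cell $c$ witnesses this, option 1 outputs it with probability at least $e^{-K\Delta_c}/2$, and $T(c)\ge e^{-K\Delta_c}$. Allowing for the loss in~\eqref{eq:piece}, the conclusion holds with $\Delta=\Delta_c/2$. If the remainder is the witness, it holds with $\Delta=1/2$.

If $\cP$ is neither rich nor calm, then fresh anchors give a rich $\cQ$ with probability at least $2^{-\Lambda-2}$, and option 2 succeeds in the same way.

If $\cP$ is calm, the last batch contains a successful trial, which did not report a split. Option 3 picks it with probability at least $e^{-c_2K\log^3n}$, and Lemma~\ref{lem:finish} gives the conclusion with $\Delta=0.05$.

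The value of $\Delta$ depends on earlier random choices. Round it down to the form $2^ih/2$, and take the most likely of the $O(\log n)$ values. All of the additional factors above, such as $2^{-\Lambda}$ and $h/(4\nu)$, are $e^{-O(Kh\log k)}$. They are absorbed when $c_1$ is large.

Finally, each test we use is a subspace, ellipsoid or halfspace condition on $x$, $\hat x$ or $\tilde x$. After clearing a square root, it is a Boolean combination of $O(1)$ inequalities of degree at most $4$ in the original coordinates. The partition $\cP$ involves $e^{O(K)}$ tests, and the large cells of $\cQ$ involve at most $e^K$ more. This gives the bound on the size.
\end{proof}

\begin{reminder}{Theorem~\ref{thm:real}}
Intersections of $k$ halfspaces over $\R^n$ can be PAC learned in time $2^{O(n^{5/6}\log^3n\log^2k)}\poly(1/\eps)$.
\end{reminder}
\begin{proof}
By boosting, it suffices to give a weak learner. Let $\alpha=e^{-K'(\ln(4k)+1)}$, and draw $m=\poly(1/\alpha)$ examples. If $|Y|<|X|/2$, a constant hypothesis suffices. Otherwise some facet $w$ has $|T|\ge|Y|/k\ge|X|/(2k)$.

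Apply Lemma~\ref{lem:move}, restrict the examples to the region it outputs, and repeat until the current region is final. Give up after $O(h^{-1}\log k)$ steps. While the region is not final, the ratio $\rho=|T|/|X|$ of the current sets is less than $2$. Each successful step either ends the process or multiplies $\rho$ by at least $e^\Delta$. By induction, from ratio $\rho$ we reach a final region with probability at least $e^{-K'(\ln(2/\rho)+1)}$, while keeping at least this same fraction of $T$.

So $O(1/\alpha)$ repetitions are likely to find a final region $\Omega$ with $|Y\cap\Omega|\ge\alpha m/(3k)$. Its size is $2^{O(K)}\poly(\log k)$. Predict ``negative'' on $\Omega$, and the majority label outside it. This hypothesis has advantage $\Omega(\alpha/k)$ on the sample, and by uniform convergence also on the distribution. Since $\ln(1/\alpha)=O(n^{5/6}\log^3n\log^2k)$, the theorem follows.
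\end{proof}

\section{Conclusion}

Polytopes with polynomially many facets can be learned in subexponential time, with no assumption on the distribution. We close with two questions.

First, our exponent in $\R^n$ is $5/6$, whereas on the cube it is $1/2$. We do not know whether high-precision inputs really make the problem harder. One visible source of loss is that each anchor receives its own $j$ examples, even when many anchors span the same directions.

Second, the statistical query lower bound of $2^{\Omega(\sqrt n)}$ uses about $\sqrt n$ facets. In~\cite{ACW16}, combining sampling with Chebyshev polynomials turns a square root into a cube root. Can a similar combination learn an intersection of \emph{two} halfspaces in time $2^{O(n^{1/2-\gamma})}$ for some $\gamma>0$?

\end{document}
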